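\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\dist}{\operatorname{dist}}

\title{Degree Growth of Iterates of Curves under Endomorphisms of the Projective Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the growth of the degree of an irreducible curve $C$ under an arbitrary endomorphism $f$ of $\bP^2_\C$ of degree $d\ge2$. The sequence $\deg f^n(C)$ is either bounded, or equal to $d^n\deg(C)/M$ for a fixed integer $M$ and all large $n$. It is bounded exactly when $C$ is preperiodic or its iterates are eventually leaves of an invariant web. This answers a question of Saleh and Yap for the projective plane.

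If $f$ preserves no web, we also bound $M$ in terms of $f$ and the geometric genus of $C$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main Results}
Let $f$ be a surjective endomorphism of a complex projective surface and let $C$ be an ample irreducible curve. The cycles $f^n_*[C]$ grow at the rate of the first dynamical degree of $f$. The curves $f^n(C)$ can grow more slowly, because $f^n$ need not be birational on $C$. Saleh and Yap \cite[Question 1.14]{SY} ask for which curves the two rates agree, and they treat products of two polynomials. We answer the question for every endomorphism of $\bP^2$.

A \emph{web} on $\bP^2$ is a finite nonempty union $W$ of irreducible surfaces in the bundle of tangent directions, each dominating $\bP^2$. In particular, a foliation is a web. A \emph{leaf} of $W$ is an irreducible algebraic curve whose tangent directions lie in $W$. We say that $f$ \emph{preserves} $W$ if its differential permutes the components of $W$.

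\begin{theorem}\label{main}
Let $f$ be an endomorphism of $\bP^2_\C$ of degree $d\ge2$ and let $C$ be an irreducible curve. Exactly one of the following holds.
\begin{enumerate}
\item The curve $C$ is preperiodic, or $f$ preserves a web having $f^n(C)$ as a leaf for all large $n$. In this case $\deg f^n(C)$ is bounded.
\item There is an integer $M\ge1$ such that, for all large $n$,
\[
\deg f^n(C)=\frac{d^n\deg C}{M}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The formula in (2) is the one obtained in \cite[Theorem 1.1]{SY} for products of polynomials. A product of two polynomials of the same degree extends to an endomorphism of $\bP^2$. For such maps, Theorem \ref{main} removes both the product structure and the assumption that the map be polynomial, and puts no other hypothesis in their place. We do not treat products of polynomials of different degrees, nor the question of Saleh and Yap on other surfaces.
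\end{remark}

The following examples show that webs must appear in the statement, and that it does not extend to all polarized endomorphisms of surfaces.

\begin{example}
A map $[P(x,y):Q(x,y):R(x,y,z)]$ sends lines through $[0:0:1]$ to lines, and most of these lines are not preperiodic.
\end{example}

\begin{example}
Let $E$ be an elliptic curve and let $f(x,y)=(4x-2y,2x+4y)$ on $E\times E$. This map multiplies the product polarization by $20$. The $n$-th image of $E\times\{0\}$ is parametrized by $t\mapsto(a_nt,b_nt)$, where $a_n+b_n\sqrt{-1}=(2+\sqrt{-1})^n$. As $a_n$ and $b_n$ are coprime, its degree is $5^n$.
\end{example}

Endomorphisms of $\bP^2$ preserving a web were classified by Dabija--Jonsson and Favre--Pereira \cite{DJ,FP11,FP15}. For all other maps our result is uniform in $C$.

\begin{theorem}\label{uniform}
Assume that $f$ preserves no web, and let $g_0\ge0$. There is $n_0=n_0(f,g_0)$ such that, for every non-preperiodic irreducible curve $C$ of geometric genus at most $g_0$, the formula in Theorem \ref{main}(2) holds for all $n\ge n_0$, with $M\le d^{2n_0}$.
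\end{theorem}

No such bound holds for $(x^2,y^2)$, as the rational curves $y=x^{2^k}+1$ show. Theorem \ref{uniform} rests on the following statement, where bigness refers to a smooth projective model.

\begin{theorem}\label{big}
Assume that $f$ preserves no web. For all large $k$, every irreducible component of
\[
\{(x,y)\in\bP^2\times\bP^2: f^k(x)=f^k(y)\}
\]
on which $f^{k-1}(x)$ and $f^{k-1}(y)$ do not agree identically has big cotangent bundle.
\end{theorem}

\subsection{Earlier Work and Fibre Products of Iterates}
The closest earlier result is \cite[Theorem 1.1]{SY}. Its proof uses B\"ottcher coordinates at a point where $C$ meets a totally invariant curve. We borrow this local argument in Lemma \ref{homog}, but most endomorphisms of $\bP^2$ have no totally invariant curve. Sequences of curves of bounded degree were studied by Xie \cite[Proposition 8.5]{Xie}, and Zhong \cite{Zho} relates periodic curves of bounded degree to webs.

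Our approach is global. A step at which $f$ is not birational on $f^n(C)$ produces curves of bounded genus in fibre products of iterates of $f$. By a theorem of Bogomolov \cite{Bog77}, these curves have bounded degree if the fibre product has big cotangent bundle. The main work is to understand how bigness can fail along an infinite tower of fibre products. We use Bogomolov instability in the manner of Reider \cite{Rei}, and we construct pencils from stabilizers of surfaces in tori, a device also used by Sun and Zhao \cite{SZ}. Maps preserving a web require in addition an $\ell$-adic argument modelled on that of Bell, Matsuzawa and Satriano \cite{BMS}.

\subsection{Outline of the paper.}
Section \ref{sec:prelim} collects facts on curves and webs and defines a class of special endomorphisms. Section \ref{sec:orbits} attaches three numerical invariants to a tower of fibre products, and Section \ref{sec:vanishing} analyzes their vanishing. Section \ref{sec:wild} applies this to a hypothetical counterexample to Theorem \ref{main}. The three theorems are proved in Section \ref{sec:proofs}. The special endomorphisms are treated separately in Section \ref{sec:special}.

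\section{Preliminaries on Curves and Webs}\label{sec:prelim}
Throughout, $f$ is an endomorphism of $\bP^2$ of degree $d\ge2$ and $H$ is the class of a line. Curves are irreducible, and genus means geometric genus. For a curve $C$, put $C_n=f^n(C)$ and let $\delta_n\le d^2$ be the degree of $f:C_n\to C_{n+1}$. The projection formula gives
\begin{equation}\label{eq:proj}
\delta_n\deg C_{n+1}=d\deg C_n.
\end{equation}
We call $C$ \emph{wild} if $\deg C_n$ is unbounded and $\delta_n>1$ infinitely often. Equivalently, both $\deg(f^n|_C)$ and $d^n/\deg(f^n|_C)$ are unbounded. This is unaffected by replacing $f$ by an iterate or $C$ by an image. Our goal is to show that there are no wild curves.

We shall often use the following consequence of the Riemann--Hurwitz formula. Given boundedly many covers of a curve, of bounded degree and bounded genus, the components of their fibre product have bounded genus.

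\subsection{Webs}\label{sub:webs}
Let $W$ be an irreducible web and let $\varpi:X\to\bP^2$ be the normalization of $\bP^2$ in its function field. The surface $X$ carries a tautological foliation $\cF$, and all but finitely many leaves of $W$ are images of $\cF$-invariant curves. By Jouanolou's theorem \cite{Jou}, either there are finitely many $\cF$-invariant curves, or they are the components of the fibres of a map $\pi:X\dashrightarrow T$ to a smooth projective curve, with irreducible general fibre. In the second case we call $W$ \emph{integrable}. In both cases the leaves have bounded degree. The same holds on any projective surface.

\begin{fact}[Bogomolov \cite{Bog77}]\label{bog}
On a smooth projective surface $Y$ with big cotangent bundle, curves of bounded genus have bounded degree.
\end{fact}

Indeed, take a nonzero section of $S^m\Omega_Y\otimes A^{-1}$ with $A$ ample. A curve $\Gamma$ with $A\cdot\Gamma>m(2g(\Gamma)-2)$ lies in its zero locus or is a leaf of the web it defines.

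Suppose that $f$ preserves $W$. Then $f$ lifts to a finite map $g:X\to X$ with $g^*\cF=\cF$. Since $df$ is invertible at a general point, $g$ maps a general fibre of $\varpi$ bijectively onto a fibre. As $f$ is finite and flat, the map $(g,\varpi):X\to X\times_{\varpi,f}\bP^2$ is therefore surjective. Hence, for every plane curve $B$,
\begin{equation}\label{eq:lift}
\text{each curve in $X$ above $f(B)$ is the image under $g$ of a curve above $B$.}
\end{equation}
If $W$ is integrable, then $\pi g=p\pi$ for some $p:T\to T$. General fibres of $\pi$ have the same degree, so $g$ has degree $d$ on them, and $\deg p=d$.

\begin{lemma}\label{bounded}
For every $e$ there is $k$ such that, if $\deg f^j(B)\le e$ for $0\le j\le k$, then $\deg f^j(B)\le e$ for all $j\ge0$. With finitely many exceptions, these curves $B$ are leaves of finitely many irreducible integrable webs, each preserved by an iterate of $f$.
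\end{lemma}
\begin{proof}
The inequality $\deg f^j(B)\le e$ says that $f^j_*B$ is a multiple of an effective divisor of degree at most $e$. This is a closed condition on the variety of irreducible curves of degree at most $e$. The first claim follows by Noetherianity, and the curves in question form a variety $\mathcal C$.

If $d^j>e^3$, then $f^j$ has degree greater than $e^2$ on each $B\in\mathcal C$. So for general $x\in B$, the curve $B$ contains more than $e^2$ points of the finite set $f^{-j}(f^j(x))$. If $\dim\mathcal C\ge2$, some $x$ has this property for infinitely many $B$, and two of them contradict B\'ezout's theorem. Thus $\dim\mathcal C\le1$.

Each one-dimensional component of $\mathcal C$ defines an irreducible integrable web, and $df$ maps this finite set of webs to itself. The number of directions over a general point cannot decrease under $df$, so it is constant along a cycle. A web in a cycle therefore contains all the directions that are mapped to the next one. It follows that all our webs lie in cycles.
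\end{proof}

\subsection{Ramification along curves}
A curve is \emph{postcritical} if it equals $f^j(R)$ for a critical curve $R$ and some $j\ge1$, and \emph{free} otherwise. Iterated preimages of a free curve are free, and the iterates of $f$ are unramified above its generic point. For a given curve $B$,
\begin{equation}\label{eq:finite}
\begin{gathered}
\text{only finitely many postcritical curves $B'$ satisfy}\\
\text{$f^j(B')=B$ or $f^j(B')=f^j(B)$ for some $j\ge0$.}
\end{gathered}
\end{equation}
Indeed, if $B'=f^l(R)$ with $R$ not preperiodic, the first equation determines $j+l$ and the second determines $l$.

A curve $B$ is \emph{exceptional} if it has finitely many iterated preimages. These are then permuted by $f$, so $f^{k*}B=d^kB$ for some $k\ge1$. Hence images and preimages of non-exceptional curves are non-exceptional. By \eqref{eq:finite}, a non-exceptional curve has a free iterated preimage.

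We call $B$ \emph{mixed} if, for some $k$, the map $f^k$ has different ramification indices along two free components of $f^{-k}(B)$. A mixed curve is postcritical and non-exceptional, and its image is mixed. In particular a free curve with a mixed forward image is not periodic, so its sufficiently deep preimages avoid any given finite set of curves.

We call $f$ \emph{special} if it has no mixed curve, or if it preserves a foliation with a rational first integral that is constant on each mixed curve. The following statement is proved in Section \ref{sec:special}, independently of the sections in between.

\begin{proposition}\label{special}
A special endomorphism preserves a web and has no wild curve.
\end{proposition}

\begin{lemma}\label{integrable}
If $f$ has a mixed curve, then every irreducible web preserved by an iterate $f^k$ is integrable.
\end{lemma}
\begin{proof}
Let $g$ be the lift of $f^k$ to $X$, and suppose that there are finitely many $\cF$-invariant curves. As in \cite[Section 2]{FP11}, we have $K_\cF=g^*K_\cF+R$, where $R$ is the part of the ramification divisor that is not $\cF$-invariant. Thus
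\[
(1-d^k)\,K_\cF\cdot\varpi^*H=R\cdot\varpi^*H.
\]
If $R\ne0$, then $K_\cF$ is not pseudo-effective on any resolution, and $\cF$ is a fibration by rational curves by Miyaoka's theorem \cite[Chapter 7]{Bru}. So $R=0$.

Let $B$ be mixed and let $\tilde B$ be a curve above it. By \eqref{eq:lift} it has infinitely many iterated preimages, so neither it nor they are $\cF$-invariant. Hence each $g^j$ is unramified above $\tilde B$. By \eqref{eq:lift} again, the ramification index of $f^{kj}$ along any component of $f^{-kj}(B)$ outside the branch locus of $\varpi$ equals that of $\varpi$ along $\tilde B$. For large $j$ this contradicts the choice of $B$.
\end{proof}

\subsection{Genus and class}
Let $B^\vee$ be the dual of a plane curve $B$, with $\deg B^\vee=0$ for a line.

\begin{lemma}\label{genus}
The genus of $B$ is $O(N^{3/2})$, where $N=\deg B+\deg B^\vee$.
\end{lemma}
\begin{proof}
In general affine coordinates, the poles of $x$, $y$ and $z=dy/dx$ on the normalization of $B$ are bounded by an effective divisor $A$ of degree at most $N$. Since $h^0(sA)\le sN+1$, a nonzero relation $F(x,y,z)=0$ of minimal degree $s$ has $s=O(N^{1/2})$. If $F$ does not involve $z$, then $\deg B\le s$ and we are done.

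Otherwise $\theta=F_z\,d/dx$ is a nonzero vector field on $B$, with
\[
\theta x=F_z,\qquad\theta y=zF_z,\qquad\theta z=-F_x-zF_y.
\]
It preserves the ring $\C[x,y,z]$, hence its normalization \cite{Sei}. At a pole of $w\in\{x,y,z\}$ we have $\theta=(\theta w)\,d/dw$ with $d/dw$ regular. So the poles of $\theta$ are bounded by $sA$, and $2g(B)-2\le sN$.
\end{proof}

\section{Generic Orbits and Cotangent Bundles}\label{sec:orbits}
In this section we set up a language for towers of fibre products of iterates. Let $\K$ be an algebraic closure of $\C(\bP^2)$, let $x_0\in\bP^2(\K)$ be the generic point, and put $x_n=f^n(x_0)$. An \emph{orbit} is a sequence $\xi=(\xi_i)_{i\in\Z}$ in $\bP^2(\K)$ with $f(\xi_i)=\xi_{i+1}$ and $\xi_i=x_i$ for all large $i$. The formula
\[
\dist(\xi,\zeta)=\inf\{d^i:\xi_i=\zeta_i\}
\]
defines an ultrametric on the set of orbits, with compact balls.

A \emph{model} is a smooth projective surface $Y$, with an embedding $\C(Y)\subset\K$, on which $x_n$ is a morphism for large $n$. Put $L=d^{-n}x_n^*H$, so that $\xi_i^*H=d^iL$ whenever $\xi_i$ is a morphism on $Y$. We divide all intersection numbers on $Y$, and on $\bP^1$-bundles over $Y$, by $L^2$. They are then unchanged by passing to a larger model, which we do freely.

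Given orbits $\xi,\zeta$ and $k\in\Z$, there is $\tau\in\operatorname{Aut}(\K/\C)$ with $\tau(\xi_i)=\zeta_{i+k}$ for all $i$. It permutes the orbits by the rule $(\tau\eta)_{i+k}=\tau(\eta_i)$, and it multiplies distances and $L$-degrees of divisors by $d^k$. We refer to this as \emph{homogeneity}.

\subsection{Three invariants}
Let $S$ be a finite nonempty set of orbits. Let $Y_{S,i}\subset(\bP^2)^S$ be the surface with generic point $(\xi_i)_{\xi\in S}$. On a suitable model $Y$ birational to it, the sheaf
\[
E_{S,i}=\sum_{\xi\in S}\xi_i^*\Omega_{\bP^2}\subset\Omega_Y
\]
is locally free of rank two. It grows when $S$ grows or $i$ decreases. Since $\Omega_{\bP^2}(2)$ is globally generated, the classes
\[
t_{S,i}=\cO_{\bP(E_{S,i})}(1)+2d^iL,\qquad M_{S,i}=c_1(E_{S,i})+4d^iL
\]
are nef. Moreover $t_{S,i}^2\cdot A=M_{S,i}\cdot A$ for every class $A$ on $Y$. Put
\[
\alpha(S)=\lim_{i\to-\infty}M_{S,i}\cdot L,\qquad
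\beta(S)=\lim_{i\to-\infty}M_{S,i}^2,\qquad
\gamma(S)=\lim_{i\to-\infty}t_{S,i}^3.
\]
We recall that, by the Hodge index theorem, nef classes on a surface satisfy
\begin{equation}\label{eq:hodge}
A^2\,(A'\cdot L)\le2(A\cdot A')(A\cdot L).
\end{equation}

\begin{lemma}\label{invariants}
The three limits exist, and the error at index $i\le0$ is $O(d^i)$. Moreover:
\begin{enumerate}
\item If $\gamma(S)>0$, then $Y_{S,i}$ has big cotangent bundle for $i\ll0$.
\item If $S\subset S'$, $\beta(S)>0$ and $\gamma(S')=0$, then $\alpha(S')\le2\alpha(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E\subset E'$ be bundles of rank two on a model, and let $J$ be the divisor of $\det E\to\det E'$. Then $E'(-J)\subset E$. So on a common resolution of $\bP(E)$ and $\bP(E')$, the difference of the tautological classes is a divisor $G$ with $0\le G\le J$. The image of $G$ on $\bP(E)$ is at least $J/2$, since its multiplicity above a prime divisor of $Y$ is the larger of the two elementary divisors of $E'/E$.

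Take $E=E_{S,i}$ and $E'=E_{S,j}$ with $j\le i\le0$. Then $J$ is at most the sum, over $\xi\in S$, of the pullbacks by $\xi_j$ of the ramification divisor of $f^{i-j}$. This sum has class $3|S|(d^i-d^j)L$. Hence $M_{S,j}-M_{S,i}$ and $t_{S,j}-t_{S,i}$ lie between $-cd^iL$ and $cd^iL$, for a constant $c$, in the order given by effective classes. As all the classes are nef, the first assertion follows.

If $\gamma(S)>0$, then $t_{S,i}^3>3t_{S,i}^2\cdot2d^iL$ for $i\ll0$. By Siu's criterion \cite[Theorem 2.2.15]{Laz}, $E_{S,i}$ is big, and so is $\Omega_Y$. This proves (1).

For (2), take $E=E_{S,i}$ and $E'=E_{S',i}$, with classes $t,M$ and $t',M'$. Then
\[
t'^3\ge t'\cdot t^2\ge G\cdot t^2\ge\tfrac12(M'-M)\cdot M.
\]
So $M'\cdot M\le\beta(S)+o(1)$, and \eqref{eq:hodge} gives $\beta(S)\alpha(S')\le2\beta(S)\alpha(S)$.
\end{proof}

\subsection{Valuations}\label{sub:val}
By a \emph{valuation} we mean an extension $v$ to $\K$ of the order of vanishing along a plane curve $B$, viewed on $\C(x_0)$. We give the valuations above $B$ the Galois-invariant measure of mass $\deg B$. The valuations that agree with a given one on a finitely generated field form a set of positive measure. For a divisor $A$ on a model, let $v(A)$ be the value of a local equation. The projection formula reads
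\begin{equation}\label{eq:int}
A\cdot L=\int v(A)\,dv.
\end{equation}

The restriction of $v$ to $\C(\xi_i)$ is a positive rational multiple $a_i(\xi,v)$ of the order of vanishing along a plane curve, which we denote by $\xi_i(v)$. For $i\le k$, the ratio $a_k/a_i$ is the ramification index of $f^{k-i}$ along $\xi_i(v)$. Thus $a_i(\xi,v)$ decreases to a limit $a(\xi,v)$ as $i\to-\infty$. The limit equals $a_i(\xi,v)$ if $\xi_i(v)$ is free, and it is $0$ if $\xi_i(v)$ is exceptional. Applying \eqref{eq:int} to ramification divisors gives
\begin{equation}\label{eq:tail}
\int\bigl(a_k(\xi,v)-a(\xi,v)\bigr)\,dv=3d^k.
\end{equation}

On the set $\{\xi_k(v)=B\}$, consider the finite measure $a_k(\xi,v)\,dv$. By \eqref{eq:int} it gives mass $rd^i\deg B'$ to $\{\xi_i(v)=B'\}$, where $r$ is the ramification index of $f^{k-i}$ along $B'$. So $\xi_k(v),\xi_{k-1}(v),\dots$ is a Markov chain, which passes from a curve to each component of its preimage with probability at least $d^{-2}$. By \eqref{eq:finite}, for almost every $v$ the curves $\xi_i(v)$ are either exceptional or free for $i\ll0$.

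Near a general point of the centre of $v$ on a model, choose analytic coordinates in which $x_n$, for $n$ large, has the form $(u,w)\mapsto(u,w^R)$. Each $\xi_i$ through which $x_n$ factors then has the form $(u,w^r)$ in the same source coordinates, and
\begin{equation}\label{eq:local}
\xi_i^*\Omega_{\bP^2}=\langle du,\;w^{r-1}dw\rangle,\qquad r\,v(w)=a_i(\xi,v).
\end{equation}
For $S=\{\xi,\zeta\}$, let $P_i(\xi,\zeta)$ be the divisor of $\det\xi_i^*\Omega_{\bP^2}\to\det E_{S,i}$. It is effective of class $M_{S,i}-d^iL$. By \eqref{eq:local},
\[
v(P_i(\xi,\zeta))=\bigl(a_i(\xi,v)-a_i(\zeta,v)\bigr)^+.
\]
Together with \eqref{eq:int} and \eqref{eq:tail}, this yields
\begin{equation}\label{eq:rho}
\rho(\xi,\zeta):=\alpha(\{\xi,\zeta\})=\int\bigl(a(\xi,v)-a(\zeta,v)\bigr)^+dv\le3\dist(\xi,\zeta).
\end{equation}
The function $\rho$ is symmetric by definition, so it is a continuous pseudometric.

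We say that $v$ \emph{separates} $\xi$ from $\zeta$ if $\xi_k(v)$ and $\zeta_k(v)$ are free for some $k$ and $a(\xi,v)>a(\zeta,v)$. Such a $v$ exists if and only if $\rho(\xi,\zeta)>0$. In that case $\xi_n(v)$ is mixed whenever $\xi_n=\zeta_n$. In particular the curves $\xi_i(v)$, $i\le k$, are distinct.

\section{Vanishing of the Invariants}\label{sec:vanishing}
We now determine what the vanishing of $\gamma$, $\alpha$ or $\beta$ for a pair of orbits says about $f$.

\begin{proposition}\label{web}
If $S=\{\xi,\zeta\}$ satisfies $\gamma(S)=0$ and $\beta(S)>0$, then $f$ preserves a web.
\end{proposition}
\begin{proof}
Let $K_i=\xi_i^*\Omega_{\bP^2}\cap\zeta_i^*\Omega_{\bP^2}$ and let $V_i$ be its dual. The exact sequence
\[
0\to K_i\to\xi_i^*\Omega_{\bP^2}\oplus\zeta_i^*\Omega_{\bP^2}\to E_{S,i}\to0
\]
shows that $V_i$ is a globally generated bundle with
\[
c_1(V_i)=M_{S,i}+2d^iL,\qquad c_2(V_i)=t_{S,i}^3+3d^{2i}=O(d^i).
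\]
For $i\ll0$ we have $c_1^2>4c_2$. Bogomolov's instability theorem \cite{Bog78} gives an exact sequence
\[
0\to\cO(N_i')\to V_i\to I_Z(N_i)\to0
\]
with $Z$ finite and $N_i'-N_i$ big. The divisor $N_i$ is nef, so $N_i^2\le N_i\cdot N_i'\le c_2(V_i)$. Hence $c_1(V_i)\cdot N_i=O(d^i)$, and \eqref{eq:hodge} gives $N_i\cdot L=O(d^i)$.

The subsheaf $\cO(-N_i)\subset K_i$ spans a line $\lambda_i$ in the $\K$-plane $\Omega_{\K/\C}$. Since $K_i\subset K_{i-1}$, the inequality $\lambda_i\ne\lambda_{i-1}$ would force $c_1(V_{i-1})\cdot L\le(N_i+N_{i-1})\cdot L$. As $\alpha(S)>0$, the line $\lambda_i$ is independent of $i\ll0$.

For $z\in\K$, let $h(z)$ be the $L$-degree of its polar divisor. This height vanishes only on $\C$. For a line $\lambda\subset\Omega_{\K/\C}$, let $\lambda^{(i)}$ be its slope in the basis formed by the differentials of the affine coordinates of $\xi_i$. Call $\lambda$ \emph{flat} if $h(\lambda^{(i)})=O(d^i)$ as $i\to-\infty$. The line just constructed is flat, because its slope is a ratio of two sections of $\cO(N_i)$.

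The cross-ratio of four flat lines has height $O(d^i)$ for all $i\le0$, so it is constant. Conversely, a line having constant cross-ratio with three flat lines is flat. Thus there are one or two flat lines, or they form a copy of $\bP^1(\C)$. An automorphism $\tau$ with $\tau(\xi_i)=\xi_{i+1}$ permutes them and preserves their cross-ratios. In every case $\tau^2$ fixes a flat line $\lambda$.

The pair $(\xi_0,\lambda)$ is the generic point of an irreducible web. Its image under $df^2$ is $(\xi_2,\lambda)=\tau^2(\xi_0,\lambda)$, a generic point of the same web. The union of this web and its image is preserved by $f$.
\end{proof}

The next lemma will be used twice to recognize special maps.

\begin{lemma}\label{pencil}
Let $\cU\subset\C(\bP^2)^*$ be a subgroup stable under $f^*$. Assume that:
\begin{enumerate}
\item whenever $\phi_1,\dots,\phi_r\in\cU$ map $\bP^2$ dominantly to a surface in $\Gm^r$, this surface has infinite stabilizer;
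\item for each mixed curve, infinitely many curves in its grand orbit occur in divisors of elements of $\cU$.
\end{enumerate}
Then $f$ is special.
\end{lemma}
\begin{proof}
We may assume that there is a mixed curve. There is a rational vector field $\partial\ne0$ with $\partial\phi/\phi\in\C$ for all $\phi\in\cU$. This is clear if $\cU$ has transcendence degree at most one. Otherwise, by (1), the fields with this property for a finite subset of transcendence degree two form a vector space of dimension one or two. These spaces decrease as the subset grows, so their intersection is nonzero.

A zero or pole of $\phi\in\cU$ is a leaf of the foliation $\cF$ defined by $\partial$, unless it is a zero or pole of $\partial$. So $\cF$ has infinitely many leaves, and hence a rational first integral. The same reasoning, applied to $f^*\cU$, shows that $\cF$ and $f^*\cF$ share infinitely many leaves. They therefore coincide. The set of leaves is then a union of grand orbits, and it contains every mixed curve by (2).
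\end{proof}

\begin{proposition}\label{alpha}
If $\rho$ vanishes on a pair of distinct orbits, then $f$ is special.
\end{proposition}
\begin{proof}
Write $\xi\sim\xi'$ when $\rho(\xi,\xi')=0$.

\textbf{Step 1.} \emph{There is $N\ge0$ such that, if $\xi\sim\xi'$ and $\zeta_i=\xi_i$, then some $\zeta'\sim\zeta$ satisfies $\zeta'_{i+N}=\xi'_{i+N}$.}

In the ball of radius $1$ about $\zeta$, the orbits at distance greater than $d^{-1}$ from every orbit equivalent to $\zeta$ form a compact set. On it, $\rho(\zeta,\cdot)$ is at least some $\varepsilon>0$. By homogeneity, whenever $\dist(\zeta,\eta)\le d^k$ and $\rho(\zeta,\eta)<\varepsilon d^k$, some $\zeta'\sim\zeta$ has $\dist(\zeta',\eta)\le d^{k-1}$. In our situation $\rho(\zeta,\xi')\le3d^i$. Choose $N$ with $\varepsilon d^N>3$, and apply this repeatedly with $\eta=\xi'$, lowering $k$ to $i+N+1$.

\textbf{Step 2.} \emph{If $\xi\sim\xi'$ and $\xi_i(v)$ is mixed, then $\xi'_{i+N}(v)$ is mixed.}

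There are orbits $\zeta,\eta$ with $\zeta_i=\eta_i=\xi_i$, and $j<i$, such that $\zeta_j(v)$ and $\eta_j(v)$ are free and $a_j(\zeta,v)>a_j(\eta,v)$. Let $\zeta',\eta'$ be given by Step 1. By \eqref{eq:rho}, equivalent orbits have the same function $a$ almost everywhere. So almost every valuation agreeing with $v$ on $\C(\zeta_j,\eta_j,\xi'_{i+N})$ separates $\zeta'$ from $\eta'$. As $\zeta'_{i+N}=\eta'_{i+N}=\xi'_{i+N}$, the claim follows.

\textbf{Step 3.} Let $B$ be mixed and let $D$ be a free curve with $f^k(D)=B$. Put
\[
F_\xi(v)=\max\{v(\xi_0'^*D):\xi'\sim\xi\}.
\]
The nonzero values in this set are all equal, since no valuation separates equivalent orbits. By Step 1, the set $\{\xi'_0:\xi'\sim\xi\}$ depends only on $\xi_{-N}$, so it is stable under the Galois group of $\K$ over $\C(\xi_{-N})$. Hence
\[
F_\xi(v)=v(\xi_{-N}^*D')
\]
for a nonzero formal sum of curves $D'$ with nonnegative rational coefficients. By homogeneity, $D'$ does not depend on $\xi$.

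If $F_\xi(v)>0$, then $\xi_{k+N}(v)$ is postcritical by Step 2, and it has the same image as $f^N(B)$ under a large iterate. By \eqref{eq:finite}, $D'$ is a finite sum, supported in the grand orbit of $B$. Since $F_\xi=F_{\xi'}$ for $\xi\sim\xi'$, homogeneity gives
\begin{equation}\label{eq:sat}
v(\xi_i^*D')=v(\xi_i'^*D')\qquad\text{for all $v$, all $i$, and all $\xi\sim\xi'$.}
\end{equation}

\textbf{Step 4.} Let $\cU$ be the group of functions $\phi$ with $\phi(\xi'_0)/\phi(\xi_0)\in\C^*$ whenever $\xi\sim\xi'$. It is stable under $f^*$ by homogeneity. By \eqref{eq:sat}, it contains the functions whose divisor is a multiple of $f^{j*}D'-d^jD'$. This gives condition (2) of Lemma \ref{pencil}.

By hypothesis and homogeneity, the class of $\xi$ contains orbits at every distance $d^k$ from $\xi$. So the set $\{\xi'_0:\xi'\sim\xi\}$ is infinite. A generically finite map $(\phi_1,\dots,\phi_r)$ sends it to infinitely many generic points of the image surface, which differ by constant translations. This gives condition (1).
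\end{proof}

\begin{proposition}\label{all}
If $\gamma(S)=0$ for every finite set of orbits $S$, then $f$ is special.
\end{proposition}
\begin{proof}
By Proposition \ref{alpha} we may fix a pair $S_0$ with $\alpha(S_0)>0$. By homogeneity $\alpha$ is unbounded, so Lemma \ref{invariants}(2) gives $\beta(S)=0$ for all $S$.

Fix $i$, and a model $Y$ carrying the nef class $Z=M_{S_0,i}$. For $j\le i$ and any pair $S=\{\eta,\eta'\}$, we have $Z\le M_{S_0,j}+4d^iL$ and $M_{S_0,j}\cdot M_{S,j}\le M_{S_0\cup S,j}^2$. Therefore
\begin{equation}\label{eq:small}
\limsup_{j\to-\infty}Z\cdot P_j(\eta,\eta')\le4d^i\rho(\eta,\eta').
\end{equation}

For a plane curve $B$ and $n$ large, let $B^{(n)}$ be the part of $x_n^*B$ that is not contracted by $x_n$. The number $Z\cdot B^{(n)}$ is the same on $Y$ and on larger models. Suppose that $B$ is mixed, with indices $r\ne r'$ along two free components of $f^{-k}(B)$. Choose an orbit through each point of $f^{-k}(x_n)$ at time $n-k$. Any $v$ with $x_n(v)=B$ has these two components as centres on two of the chosen orbits. So for $j\le n-k$ the sum of the $P_j(\eta,\eta')$ over the chosen orbits is at least $|1/r-1/r'|\,B^{(n)}$. By \eqref{eq:rho} and \eqref{eq:small},
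\begin{equation}\label{eq:ZB}
Z\cdot B^{(n)}\le c_B\,d^{i+n},
\end{equation}
with $c_B$ independent of $i$ and $n$. Such a bound also holds when only some $f^l(B)$ is mixed, since $x_n^*B\le x_{n+l}^*f^l(B)$.

Let $\mathcal B$ be a finite union of curves with a mixed forward image. Suppose that $\bP^2\setminus\mathcal B$ is of log general type. Then it has a nonzero logarithmic $m$-canonical form twisted by $-H$, for some $m\geq1$. Pulling this form back by $x_n$, we see that
\[
m\bigl(K_Y+x_n^{-1}(\mathcal B)_{\rm red}\bigr)-d^nL
\]
is effective. The curves of $Y$ contracted by $x_n$ do not depend on $n$. Intersect with $Z$, divide by $d^n$ and let $n\to\infty$. By \eqref{eq:ZB} we get $Z\cdot L\le m\,d^i\sum_{B\subset\mathcal B}c_B$. Letting $i\to-\infty$ contradicts $\alpha(S_0)>0$.

A subvariety of a torus with finite stabilizer is of log general type \cite{Iit}, and so is any variety with a dominant generically finite morphism to it. Hence Lemma \ref{pencil} applies to the group of functions whose zeros and poles all have a mixed forward image.
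\end{proof}

\begin{proposition}\label{beta}
Assume that $f$ is not special, that $\xi\ne\zeta$, and that $\beta(\{\xi,\zeta\})=0$. Then some $v$ separating $\xi$ from $\zeta$ has the following property: infinitely many of the curves $\xi_i(v)$, $i\le0$, are leaves of one irreducible integrable web preserved by an iterate of $f$.
\end{proposition}
\begin{proof}
Put $S=\{\xi,\zeta\}$. By Proposition \ref{alpha} there is a separating valuation, with free centres at some index $k$. Let $U$ be the set of valuations agreeing with it on $\C(x_0,\xi_k,\zeta_k)$. On $U$, the difference $a_i(\xi,v)-a_i(\zeta,v)$ is a constant $c>0$, independent of $i\le k$. Write $\kappa(B)=\deg B^\vee/\deg B$.

Let $\Gamma$ be the centre of some $v\in U$ on a model carrying $x_0$ and $E_{S,i}$. By \eqref{eq:local}, the map $\xi_i^*\Omega_{\bP^2}\to E_{S,i}$ has generic rank one along $\Gamma$, and its kernel is the conormal line of $\xi_i(v)$. After twisting by $\xi_i^*\cO(2)$, its image on the normalization of $\Gamma$ is thus the pullback of $\cO(1)$ by the Gauss map. A line subsheaf of a nef bundle on a curve has degree at most that of the bundle. So
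\[
M_{S,i}\cdot\Gamma\ge\kappa(\xi_i(v))\,d^i\,L\cdot\Gamma.
\]
Summing over these components of $P_i(\xi,\zeta)$, with their multiplicities, we find
\[
c\,d^i\int_U\kappa(\xi_i(v))\,dv\le M_{S,i}\cdot P_i(\xi,\zeta)\le M_{S,i}^2=O(d^i).
\]
By Fatou's lemma, for almost every $v\in U$ the curves $B_i=\xi_i(v)$ satisfy $\liminf_{i\to-\infty}\kappa(B_i)<\infty$.

For such $v$, every $B_j$ has genus at most one. Otherwise the Riemann--Hurwitz formula and \eqref{eq:proj} would give
\[
g(B_i)\ge d^{j-i}\deg B_i/\deg B_j\qquad(i\le j).
\]
But $g(B_i)=O((\deg B_i)^{3/2})$ along a subsequence by Lemma \ref{genus}, and $\deg B_i\le d^{j-i}\deg B_j$. These estimates are incompatible.

Apply L\'evy's zero--one law to the Markov chain of Section \ref{sub:val} and to the event that all its states have genus at most one. We obtain $v\in U$ for which the conditional probability of this event, given $B_i$, tends to $1$. Each component of $f^{-l}(B_i)$ has conditional probability at least $d^{-2l}$. So for every $l$ and all $i\ll0$, every component of $f^{-l}(B_i)$ has genus at most one.

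Any surface $Y_{S',j}$ is a component of a fibre power of some $f^l$, so its curves above the $B_i$, $i\ll0$, have bounded genus. If $\deg B_i$ were unbounded as $i\to-\infty$, Fact \ref{bog} and Lemma \ref{invariants}(1) would give $\gamma(S')=0$ for all $S'$, contrary to Proposition \ref{all}. So the distinct curves $B_i$, $i\le k$, have bounded degree, and Lemma \ref{bounded} applies.
\end{proof}

\section{Properties of Wild Curves}\label{sec:wild}
In this section $C$ is a wild curve. Since the degree grows at each step with $\delta_n=1$, the sequence $\deg C_n$ is unbounded along the indices with $\delta_n>1$.

A finite set of orbits $S$ is \emph{attached} to $C$ if, for every $i\ll0$, the surface $Y_{S,i}$ contains curves of bounded genus and unbounded degree, each contained in some $(C_n)^S$. Nonempty subsets of an attached set are attached. By Fact \ref{bog} and Lemma \ref{invariants}(1), an attached set has $\gamma(S)=0$.

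\begin{lemma}\label{attached}
There is an attached pair $\{\xi,\zeta\}$ with $\dist(\xi,\zeta)=1$. Let $k\ge1$, and suppose that $\deg C_n$ is unbounded along the indices with $\delta_n>1$ and $\delta_{n-k}>1$. Then there is an attached triple $\{\xi,\zeta,\eta\}$ with $\dist(\xi,\zeta)=1$ and $\dist(\xi,\eta)=d^{-k}$.
\end{lemma}
\begin{proof}
We prove the second claim; for the first, omit $c''$ below. For each such $n$, choose geometric generic points $c,c',c''$ of $C$ such that the forward orbit of $c$ first agrees with that of $c'$ at time $n+1$, and with that of $c''$ at time $n+1-k$. For $k<j\le n+1$, the image of $(c,c',c'')$ under $f^{n+1-j}$ is the generic point of a curve in the triple fibre product of $f^j$. The genus of this curve is bounded in terms of $j$ and $C$.

For each $j$, some component of the fibre product contains such curves of unbounded degree. Its image at level $j-1$ has the same property. K\"onig's lemma gives an infinite tower of such components, each finite and surjective over $\bP^2$. Embedding their function fields in $\K$ over $\C(x_0)$ gives an attached triple. The distances are as stated because our curves are Zariski dense in each component.
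\end{proof}

\begin{lemma}\label{positive}
If $f$ is not special, every attached pair $S=\{\xi,\zeta\}$ of distinct orbits has $\beta(S)>0$.
\end{lemma}
\begin{proof}
Otherwise, take $v$ and the web from Proposition \ref{beta}. Passing to an iterate, and keeping only the indices in a suitable residue class, we may assume that $f$ preserves this web. We use the notation of Section \ref{sub:webs}.

Lift $\xi$ to a $g$-orbit $\tilde\xi$ in $X(\K)$ such that one, and hence all, of the centres $\tilde\xi_i(v)$ lie in fibres of $\pi$. Lift $\zeta$ to the $g$-orbit $\tilde\zeta$ that agrees with $\tilde\xi$ at large indices. Choose $k\ll0$ such that $\xi_k(v)$ and $\zeta_k(v)$ are free, and such that $\varpi$ and $\pi$ are unramified along $\tilde\xi_k(v)$, $\tilde\zeta_k(v)$ and all their iterated preimages. Let $U$ be the set of valuations agreeing with $v$ on $\C(\tilde\xi_k,\tilde\zeta_k)$.

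For $i\le k$, put $b_i=\pi(\tilde\xi_i)$ and $b_i'=\pi(\tilde\zeta_i)$. These points of $T(\K)$ have a common image under an iterate of $p$, so $\C(b_i,b_i')$ is the function field of a smooth projective curve $T_i$. At a valuation in $U$, local parameters of $T$ at the centres of $b_i$ and $b_i'$ have the values $a(\xi,v)$ and $a(\zeta,v)$. So the ramification divisor of $b_i:T_i\to T$, pulled back to a model, has value at least $a(\xi,v)-a(\zeta,v)$ on $U$. By \eqref{eq:int}, $(K_{T_i}-b_i^*K_T)\cdot L$ is bounded below by a positive constant. Since $\deg p=d$, we have $b_i^*K_T\cdot L=O(d^i)$. We can therefore fix $i\ll0$ such that $T_i$ has genus at least two.

By \eqref{eq:lift}, each curve in $X$ above $C_n$ is the image $g^n(\tilde C)$ of one of the finitely many curves $\tilde C$ above $C$. In particular it has bounded genus. No $\tilde C$ lies in a fibre of $\pi$, since $C$ is wild. The ratio
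\begin{equation}\label{eq:ratio}
\deg\bigl(\pi|_{g^n(\tilde C)}\bigr)\big/\bigl(\varpi^*H\cdot g^n(\tilde C)\bigr)
\end{equation}
is thus positive, and it is independent of $n$ by the projection formula.

It follows that the curves in $Y_{S,i}$ which witness that $S$ is attached lift to curves of bounded genus in the surface with generic point $(\tilde\xi_i,\tilde\zeta_i)$. By the Riemann--Hurwitz formula, these lifts have bounded degree over $T_i$, and hence over $T$. By \eqref{eq:ratio} they have bounded degree, a contradiction.
\end{proof}

\begin{lemma}\label{gaps}
If an iterate of $f$ preserves an irreducible integrable web, then the set $\{n:\delta_n>1\}$ has bounded gaps.
\end{lemma}
\begin{proof}
Pass to this iterate and lift $C$ to $\tilde C\subset X$. The degrees of $f^k$ on $C_n$ and of $g^k$ on $\tilde C_n=g^n(\tilde C)$ differ by a bounded factor. So it suffices to prove the statement for $\tilde C$ and for some iterate of $g$. Replace $X$ by a resolution on which $\pi$ is a morphism; now $g$ is only rational.

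The map $p$ has infinitely many cycles with nonzero multiplier. After a further iteration we find a fixed point $z_0$ with nonzero multiplier, near which $\pi$ is smooth and $g$ is a morphism, finite on fibres. Choose a place $t_0$ of $\tilde C$ above $z_0$. By \cite{Cas}, a finitely generated field of definition $K$ embeds in $\Q_\ell$, for some prime $\ell>\deg g$, in such a way that $X,T,\pi,p$ have good reduction and the above properties persist modulo $\ell$. Then $p$ is an isometry of the residue disc $U$ of $z_0$. Let $z$ be a coordinate on $U$ vanishing at $z_0$.

Replacing $g$ by an iterate and $\tilde C$ by an image, we may assume that $t_0$ lies in a residue bidisc mapped to itself. There
\[
g(z,w)=(p(z),Q(z,w)),\qquad Q\in\Z_\ell[[z,w]].
\]
If $Q_w(0,0)$ is a unit, then $g$ is injective on the bidisc. Otherwise $\psi\mapsto Q(\cdot,\psi)\circ p^{-1}$ contracts the maximal ideal of $\Z_\ell[[z]]$. Subtracting its fixed point from $w$, we get
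\[
Q=u(z)w^a+O(w^{a+1}),\qquad u\ne0,
\]
with $|Q(z,w)|<|w|$ for $w\ne0$. Here $\ell\nmid a$, since $a$ is a product of local degrees smaller than $\ell$.

Choose $c\in\tilde C(\Q_\ell)$ in the bidisc, generic over $K$. In the second case, take $c$ so close to $t_0$ that $|u|$ is a nonzero constant on the circle $|z|=|z(c)|$. On this circle, and for $|w|$ at most some $r>0$, we can write $Q=u(z)\,b(z,w)^a$, where $b(z,\cdot)$ is injective and $|b/w-1|<1$.

Let $F$ be the compositum of the extensions of $\Q_\ell$ of degree at most $\deg g$. It is finite over $\Q_\ell$. Suppose that $g^k$ is birational on $\tilde C_n$ and that $g^{k+1}$ is not. Then there is $y\in\tilde C_n(F)$, generic over $K$, whose forward orbit first agrees with that of $g^n(c)$ at time $k+1$. We bound $k$ independently of $n$.

A self-map of a finite set is injective on its periodic points. Apply this to the reductions of $p$ and then of $g$. After boundedly many steps, both orbits lie in our bidisc, and they have the same coordinate $z$ because $p$ is injective on $U$. In the first case they then coincide.

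In the second case, after boundedly many further steps their coordinates $w,w'$ have absolute value at most $r$. If one is zero, so is the other, as the orbits merge. Otherwise $w'/w$ is a unit whose residue is raised to the $a$-th power at each step and finally equals $1$. The residue field is finite, so this residue equals $1$ after boundedly many steps. From then on, $Q(z,w)=Q(z,w')$ forces $b(z,w)=b(z,w')$, because $\ell\nmid a$, and hence $w=w'$. So $k$ is bounded.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{uniform} and \ref{big}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $C$ is wild. By Proposition \ref{special}, $f$ is not special. Lemmas \ref{attached} and \ref{positive} give a pair with $\gamma=0$ and $\beta>0$. So $f$ preserves a web by Proposition \ref{web}, and its components are integrable by Lemma \ref{integrable}. By Lemma \ref{gaps} and the pigeonhole principle, the hypothesis of the second part of Lemma \ref{attached} holds for arbitrarily large $k$.

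Let $S'=\{\xi,\zeta,\eta\}$ be the resulting triple and put $S=\{\xi,\eta\}$. Then $\gamma(S')=0$, and $\beta(S)>0$ by Lemma \ref{positive}. Lemma \ref{invariants}(2) and \eqref{eq:rho} give
\[
\rho(\xi,\zeta)\le\alpha(S')\le2\alpha(S)\le6d^{-k}.
\]
But Proposition \ref{alpha}, compactness and homogeneity show that $\rho$ has a positive lower bound on pairs at distance $1$. This is a contradiction for large $k$.

Thus $C$ is not wild. If $\delta_n=1$ for all large $n$, then (2) holds with $M=\prod_n\delta_n$, by \eqref{eq:proj}. Otherwise $\deg C_n$ is bounded, and Lemma \ref{bounded} gives (1). Conversely, the leaves of a web have bounded degree, so the two cases exclude each other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{big}]
By Propositions \ref{special}, \ref{web} and \ref{beta}, every pair of distinct orbits has $\gamma>0$. Bigness of the cotangent bundle passes to generically finite covers. So if the conclusion failed for infinitely many $k$, K\"onig's lemma would give an infinite tower of components for which it fails. This tower defines a pair of distinct orbits, contradicting Lemma \ref{invariants}(1).
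\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
Fix $k$ as in Theorem \ref{big}. Suppose that $n\ge k$ and $\delta_n>1$. Then $C_{n+1-k}\times C_{n+1-k}$ contains a curve lying in one of the components in that theorem, of genus bounded in terms of $f$ and $g_0$. By Fact \ref{bog}, $\deg C_n\le e$ for some $e=e(f,g_0)$.

The degree grows at the other steps, so $C_k,\dots,C_n$ all have degree at most $e$. If $n-k$ is at least the integer given by Lemma \ref{bounded}, then all later iterates have degree at most $e$. As $f$ preserves no web, the same lemma shows that they are finite in number, so $C$ is preperiodic. Hence $\delta_n=1$ for all $n$ beyond some $n_0(f,g_0)$, and $M\le d^{2n_0}$.
\end{proof}

\section{The Special Endomorphisms}\label{sec:special}
It remains to prove Proposition \ref{special}. We use two observations. First, suppose that an endomorphism $g$ is semiconjugate to $f$ by a dominant generically finite rational map. Then a late iterate of a wild curve lifts to a curve on which the degrees of the iterates are the same up to a bounded factor. So it is enough to exclude wild curves for $g$.

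Second, suppose that a curve meets a totally invariant curve without lying in it, and that the iterates have unbounded degree on it. Then their local degree is unbounded at one of the finitely many places of intersection; compare \cite[Lemma 4.4]{SY}.

\begin{lemma}\label{homog}
A map $f=[P(x,y):Q(x,y):z^d]$ has no wild curve.
\end{lemma}
\begin{proof}
Let $C$ be wild, so that $t=x/y$ is not constant on it, and put $p=P/Q$. Some place of $C$ on $\{z=0\}$ has unbounded local degree. The iterates of $p$ then have unbounded local degree at the corresponding value of $t$, which therefore lands on a superattracting cycle. We may assume that it is the fixed point $t=0$, of local degree $a\ge2$.

With $w=z/y$ and $q(t)=Q(t,1)$, the map is $(p(t),w^d/q(t))$. Let $u$ be a B\"ottcher coordinate for $p$ at $0$, and put $h=\prod_{j\ge0}(q\circ p^j)^{-1/d^{j+1}}$. Then
\[
u\circ p=u^a,\qquad h\circ p=qh^d.
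\]
In the coordinates $u$ and $\hat w=hw$ we have $f=(u^a,\hat w^d)$. Our branch is invariant under infinitely many pairs of roots of unity, so its Puiseux series has a single term \cite[Lemma 4.3]{SY}. That is, $\hat w^i=cu^j$ on the branch, with $i,j\ge1$ and $c\ne0$.

If $a=d$, the local degree of $f^n$ on this branch is $d^n$, and $C$ is not wild. Suppose $a\ne d$. The function $u^j/h^i=w^i/c$ is algebraic in $t$. Composing it with $p$ and dividing by its $d$-th power shows that $u^{(a-d)j}$ is algebraic. The graph of $u$ then lies in an irreducible curve invariant under $(p(t),u^a)$, with two nonconstant projections. The induced self-map of this curve has degree both $d$ and $a$, a contradiction.
\end{proof}

We need two classification results. The first is part of \cite[Theorem C]{FP11}; see also \cite{DJ}.

\begin{theorem}\label{FP}
Suppose that $f$ preserves a foliation with a rational first integral. In suitable coordinates, one of the following holds.
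\begin{enumerate}
\item The first integral is $x/y$, and $f=[P(x,y):Q(x,y):R(x,y,z)]$.
\item The first integral is $x^ay^b/z^{a+b}$, and either $f=[x^d:y^d:R]$, or $a=b=1$ and $f=[y^d:x^d:R]$. Here $R=z^e\prod_i(z^{a+b}+c_ix^ay^b)$.
\end{enumerate}
\end{theorem}

The second is the case $X=\bP^2$ of a theorem of Moraga, Y\'a\~nez and Yeong \cite[Theorem 1.4]{MYY}.

\begin{theorem}\label{MYY}
Let $(\bP^2,\Delta)$ be a log canonical pair with $K+\Delta\sim_\Q0$ and $f^*(K+\Delta)=K+\Delta$. There is a crepant morphism $(Z,\Delta_Z)\to(\bP^2,\Delta)$, composed of a finite map and a birational map extracting only log canonical places, such that $\Delta_Z$ is reduced and one of the following holds.
\begin{enumerate}
\item $Z$ is an abelian surface and $\Delta_Z=0$.
\item $Z$ is a toric surface with boundary $\Delta_Z$.
\item $Z$ fibres over an elliptic curve with general fibre $\bP^1$, and the horizontal part of $\Delta_Z$ consists of two sections.
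\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Proposition \ref{special}]
For a curve $B$ that is not mixed, let $\nu(B)$ be the ramification index of $f^k$ along any free component of $f^{-k}(B)$, with $\nu(B)=\infty$ if $B$ is exceptional. If $f(B)$ is not mixed and $r$ is the index of $f$ along $B$, then
\begin{equation}\label{eq:nu}
\nu(f(B))=r\,\nu(B).
\end{equation}

A critical curve $B$ with no mixed forward image is preperiodic. Otherwise, for large $j$, the curve $f^j(B)$ is not critical and is the only critical or postcritical component of $f^{-1}(f^{j+1}(B))$. Any other component would make $f^{j+1}(B)$ mixed. So $\deg f^j(B)=d\deg f^{j+1}(B)$ for all large $j$, which is absurd.

\textbf{Case 1: $f$ preserves a pencil containing the mixed curves.} In case (2) of Theorem \ref{FP}, the map $(s,u)\mapsto[u^{a+b}:1:su^a]$ semiconjugates
\[
\Bigl(s^e\prod_i(s^{a+b}+c_i),\;u^{\pm d}\Bigr)
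\]
to $f$. Lemma \ref{homog} applies to the second iterate of this product.

In case (1), we may take $R$ monic in $z$. By the above, only finitely many curves outside the pencil have $\nu>1$. They define orbifolds of one signature on the general lines of the pencil, where we give the base point weight $\infty$. By \eqref{eq:nu}, $f$ induces coverings of degree $d$ between these orbifolds. Their Euler characteristic is thus zero, and the signature is $(\infty,\infty)$ or $(\infty,2,2)$.

Remove the term in $z^{d-1}$ by a linear change of $z$. For the first signature we get $R=z^d$, and Lemma \ref{homog} applies. For the second we get
\[
R=\sigma^{d/2}\,T_d(z/\sqrt\sigma),\qquad\sigma(P,Q)=\sigma^d,
\]
where $T_d(u+u^{-1})=u^d+u^{-d}$ and $\sigma(x,y)$ is a homogeneous rational function of degree two. The divisor of $\sigma$ is totally invariant under $P/Q$, so it has one or two points. After a change of coordinates and an iteration, either $P/Q$ is a polynomial and $\sigma=cy^2$, or $P/Q$ is a power map and $\sigma$ is a monomial. Put $x/y=s$ or $x/y=s^2$ respectively, and $z=\sqrt\sigma\,(u+u^{-1})$. Then $f$ lifts to the product of a polynomial in $s$ and $\pm u^d$, and Lemma \ref{homog} applies again.

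\textbf{Case 2: there is no mixed curve.} The sum $\Delta=\sum(1-1/\nu(B))B$ is finite. By \eqref{eq:nu} we have $f^*(K+\Delta)=K+\Delta$, so $\deg\Delta=3$.

Call a finite cover of $\bP^2$ \emph{admissible} if its ramification indices over each $B$ divide $\nu(B)$. There are finitely many such covers of degree at most $N$. Their compositum $Z_N$ is Galois and admissible. By \eqref{eq:nu} and Abhyankar's lemma, pullback by $f$ preserves admissibility, so $f$ lifts to a polarized endomorphism $g$ of $Z_N$.

For large $N$, the surface $Z_N$ dominates the index-one cover of $K+\Delta$. The pullback of $K+\Delta$ is then the sum of $K_{Z_N}$ and a reduced totally invariant divisor. Such a pair is log canonical by \cite[Corollary 3.3]{BH}, and hence so is $(\bP^2,\Delta)$. Let $Z$ be given by Theorem \ref{MYY}. Its function field defines an admissible cover. For large $N$, therefore, $Z_N$ dominates $Z$ birationally, without ramification in codimension one over $Z\setminus\Delta_Z$.

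\emph{The abelian case.} Here $Z_N$ is an abelian surface and $g$ is affine. The Galois group of $Z_N\to\bP^2$ acts irreducibly on the tangent space, since its invariants in $H^{1,1}$ have dimension one. The linear part of $g$ normalizes this action, so it has a scalar power by Schur's lemma.

\emph{The toric case.} The part of $Z_N$ above the klt locus of $(\bP^2,\Delta)$ is totally invariant. It is a finite \'etale cover of $\Gm^2$, hence a torus, and $g$ acts on it by a monomial map followed by a translation. The degree of the polar divisor of a character, with respect to the pullback of $H$, defines a polygonal norm on the character space. The map $g^*$ multiplies this norm by $d$. So the linear part of $g$ again has a scalar power.

In these two cases an iterate of $g$ preserves every linear foliation, so $f$ preserves a web. A curve in the group on which the iterates have unbounded degree has infinite stabilizer, so it is a coset. An iterate of $g$ sends it to a translate of itself, and its images have bounded degree.

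\emph{The ruled case.} The cover $Z_N$ is \'etale over the copies of $\Gm$ in the general fibres of $Z$. So it is birationally ruled over a curve $T$ of positive genus. The map $g$ preserves this ruling, and thus $f$ preserves a web. The induced map of $T$ has degree $d$, so $T$ is elliptic and this map is \'etale.

The map $g$ lifts to a finite endomorphism of the normalized graph of the ruling. There the set of reducible fibres is finite and stable under taking preimages, hence empty. The numerical classes of curves on this graph therefore span a plane, and at most one curve is contracted in $\bP^2$. So one of the two sections in $\Delta_Z$ dominates a curve with $\nu=\infty$, and $f$ has an exceptional curve. A wild curve would now have a place of unbounded local degree. Since the map of $T$ is \'etale, its lift would lie in a fibre of the ruling, and its images would have bounded degree. This contradiction completes the proof.
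\end{proof}

\begin{thebibliography}{MYY24}

\bibitem[BH14]{BH} A. Broustet and A. H\"oring, \emph{Singularities of varieties admitting an endomorphism}, Math. Ann. \textbf{360} (2014).

\bibitem[BMS23]{BMS} J. P. Bell, Y. Matsuzawa and M. Satriano, \emph{On dynamical cancellation}, Int. Math. Res. Not. (2023).

\bibitem[Bog77]{Bog77} F. A. Bogomolov, \emph{Families of curves on a surface of general type}, Dokl. Akad. Nauk SSSR \textbf{236} (1977).

\bibitem[Bog78]{Bog78} F. A. Bogomolov, \emph{Holomorphic tensors and vector bundles on projective varieties}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{42} (1978).

\bibitem[Bru15]{Bru} M. Brunella, \emph{Birational geometry of foliations}, IMPA Monographs 1, Springer, 2015.

\bibitem[Cas76]{Cas} J. W. S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. \textbf{14} (1976).

\bibitem[DJ08]{DJ} M. Dabija and M. Jonsson, \emph{Endomorphisms of the plane preserving a pencil of curves}, Internat. J. Math. \textbf{19} (2008).

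\bibitem[FP11]{FP11} C. Favre and J. V. Pereira, \emph{Foliations invariant by rational maps}, Math. Z. \textbf{268} (2011).

\bibitem[FP15]{FP15} C. Favre and J. V. Pereira, \emph{Webs invariant by rational maps on surfaces}, Rend. Circ. Mat. Palermo \textbf{64} (2015).

\bibitem[Iit76]{Iit} S. Iitaka, \emph{Logarithmic forms of algebraic varieties}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{23} (1976).

\bibitem[Jou78]{Jou} J.-P. Jouanolou, \emph{Hypersurfaces solutions d'une \'equation de Pfaff analytique}, Math. Ann. \textbf{232} (1978).

\bibitem[Laz04]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[MYY24]{MYY} J. Moraga, J. I. Y\'a\~nez and W. Yeong, \emph{Polarized endomorphisms of log Calabi--Yau pairs}, arXiv:2406.18092.

\bibitem[Rei88]{Rei} I. Reider, \emph{Vector bundles of rank $2$ and linear systems on algebraic surfaces}, Ann. of Math. \textbf{127} (1988).

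\bibitem[Sei66]{Sei} A. Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math. \textbf{16} (1966).

\bibitem[SY26]{SY} S. Saleh and J. W. Yap, \emph{Degree growth of iterates of curves and likely intersections}, arXiv:2609.20580.

\bibitem[SZ26]{SZ} R. Sun and S. Zhao, \emph{Postcritically finite endomorphisms I: Kobayashi hyperbolicity and tautness}, arXiv:2610.11817.

\bibitem[Xie17]{Xie} J. Xie, \emph{The dynamical Mordell--Lang conjecture for polynomial endomorphisms of the affine plane}, Ast\'erisque \textbf{394} (2017).

\bibitem[Zho25]{Zho} X. Zhong, \emph{Polynomial endomorphisms of $\mathbb A^2$ with many periodic curves}, arXiv:2508.13873.

\end{thebibliography}
\end{document}
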